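\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\T{{\mathbf T}}
\def\e{\varepsilon}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}
\def\Ran{\operatorname{Ran}}

\begin{document}

\title[On the density of states at high energy]{On the density of states of almost periodic Schr\"odinger operators at high energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrated density of states of $-\Delta+V$ on $\R^d$, for $d\ge2$ and $V$ almost periodic. Parnovski and Shterenberg proved that it has a complete asymptotic expansion at high energy under arithmetic and approximation conditions on $V$. We show that smoothness cannot replace these conditions: the expansion fails for a generic smooth limit-periodic potential, and also for a generic entire one.

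The proof traps a wave of energy $k^2$ in a given periodic medium, by a small perturbation with bounded frequencies and with period a fixed power of $k$. A positive commutator estimate isolates a long chain of Bloch waves. Two successive diagonalizations then reduce the dynamics of this chain to a harmonic oscillator.
\end{abstract}

\maketitle

\section{Introduction}

The problem solved here comes from the work of Parnovski and Shterenberg~\cite{PS12}. This section presents the quantity they study, what is known about it, and the point where the known proofs stop. Our own result is stated in Section~\ref{results}.

\subsection{The model}
Let $V$ be a real, uniformly almost periodic function on $\R^d$, and let $H_V=-\Delta+V$ act on $L^2(\R^d)$. The integrated density of states $N_V(\lambda)$ is the number of states per unit volume with energy at most $\lambda$. It is the limit, as $R\to\infty$, of $R^{-d}$ times the Dirichlet counting function of $H_V$ on a cube of side $R$. The limit exists at points of continuity, and we take $N_V$ right continuous. It is also the mean value in $x$ of the spectral function $e_V(\lambda;x,x)$; see~\cite{Shu}.

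For $V=0$ one has $N_0(\lambda)=c_d\lambda^{d/2}$. For smooth $V$ the expected behaviour is a complete expansion
\begin{equation}\label{expansion}
N_V(\lambda)\sim c_d\lambda^{d/2}+\sum_{j\ge1}c_{d,j}(V)\,\lambda^{d/2-j},\qquad\lambda\to+\infty .
\end{equation}

\subsection{Methods and results in~\cite{PS12}}
For smooth periodic potentials, (\ref{expansion}) is due to Shenk and Shubin~\cite{ShSh} if $d=1$, and to Parnovski and Shterenberg if $d=2$~\cite{PS09}. The paper~\cite{PS12} treats all dimensions. It covers smooth periodic potentials, finite sums of exponentials with generic frequencies, and a class of almost periodic potentials. Roughly speaking, the latter must be well approximated by finite sums whose frequencies obey Diophantine conditions.

The proof uses a {\bf gauge transform}, which removes the potential away from resonant zones in momentum space. What remains is analysed on {\bf invariant subspaces} attached to these zones. The method was extended to pseudodifferential perturbations in~\cite{MPS}, to the spectral function in~\cite{PS16}, and to a semiclassical setting in~\cite{Iv}.

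In dimension one no arithmetic condition is needed. Galkowski, Parnovski and Shterenberg~\cite{GaPS} expand $e_V(\lambda;x,x)$, uniformly in $x$, for every $V$ that is bounded with all its derivatives. Hence (\ref{expansion}) holds for all such almost periodic potentials on the line.

\subsection{Limitations of the methods of~\cite{PS12}}
For $d\ge2$ the conditions on the frequencies serve two purposes:
\begin{itemize}
\item they control the small divisors in the gauge transform;
\item they keep the resonant zones apart, so that a succession of resonances cannot carry a momentum far along the energy sphere.
\end{itemize}
This leaves the following question.

\smallskip
\emph{Does (\ref{expansion}) hold for every smooth almost periodic potential when $d\ge2$?}
\smallskip

The conjecture of~\cite{PS16}, recalled in the introduction of~\cite{GaPS}, predicts a positive answer once it is averaged in $x$. There is a good reason to expect one. A wave of energy $k^2$ can be reversed in one collision only by a Fourier mode of frequency about $2k$, and for a smooth potential such modes have size $O(k^{-\infty})$.

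The question is also a rigid one. Perturbations that are sparse, or that vanish at infinity, do not change $N_V$. If an almost periodic potential is built in stages, then each stage has to be uniformly small, and it has to act in the presence of all the earlier ones, which fill the whole space.

\subsection{On the ideas taken from other works}
Our method follows the treatment of oceanic waves by Gallagher, Paul and Saint-Raymond~\cite{GPSR}. They diagonalize a system to all orders in a region where the eigenvalues of its leading part are separated. The mode whose leading eigenvalue vanishes is then governed by the next term of the expansion. The fast modes are controlled by a positive commutator with the position operator. We use all three features, for a system of coupled Bloch waves whose size grows with the energy.

Non-resonant Bloch waves at high energy are classical~\cite{FKT,Ka}. So is the binding of a state near a band extremum by a slowly varying potential~\cite{LK,GMS}. Chains of momentum states coupled by Bragg gratings appear in atom optics~\cite{Gad}. Small perturbations of long period are used to modify band edges in~\cite{PS17}, and the category argument for limit-periodic potentials is in the spirit of~\cite{Av}.

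Two earlier constructions of exotic spectra for $d\ge2$ are related to ours. Damanik, Fillman and Gorodetski~\cite{DFG} obtain limit-periodic operators with Cantor spectrum. Becker and Yang~\cite{BY} confine waves of positive energy with lenses and barriers, for potentials that are not almost periodic. Neither work is concerned with effects that remain of polynomial size as the energy grows, and these are the only effects that (\ref{expansion}) can detect.

\section{Main result and strategy of the proof}\label{results}

\subsection{The potentials}
Let $\mathcal T$ be the space of real trigonometric polynomials on $\R^d$ with frequencies in $\Q^d$. Each of them is periodic. We consider two Fr\'echet spaces in which $\mathcal T$ is dense.
\begin{itemize}
\item $\cL^\infty$ is the closure of $\mathcal T$ for uniform convergence of all derivatives.
\item $\cL^\omega$ is the space of real functions $V=\sum_{\eta\in\Q^d}\widehat V(\eta)e^{i\eta\cdot x}$ for which all the norms $\sum_\eta|\widehat V(\eta)|e^{r|\eta|}$, $r>0$, are finite.
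\end{itemize}
All these potentials are limit-periodic, hence almost periodic, and they are bounded with all their derivatives. Those in $\cL^\omega$ extend to entire functions that are bounded on every tube $|\operatorname{Im}x|\le r$.

\subsection{Statement of the theorem and plan of the paper}

\begin{Thm}\label{main}
Let $d\ge2$. There is a number $A>0$, depending only on $d$, such that each of the spaces $\cL^\omega$ and $\cL^\infty$ contains a dense $G_\delta$ set of potentials $V$ with the following properties.
\begin{enumerate}
\item There is a sequence $\lambda_i\to+\infty$ such that
$$
N_V(\lambda_i+\lambda_i^{-A-d})-N_V(\lambda_i-\lambda_i^{-A-d})\ge\lambda_i^{-A}.
$$
\item No $C^1$ function $\Theta$ with $\Theta'(\lambda)=O(\lambda^{d/2})$ satisfies $N_V(\lambda)-\Theta(\lambda)=o(\lambda^{-A})$. In particular $N_V$ has no complete asymptotic expansion in powers of $\lambda$, even if logarithmic factors are allowed.
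\end{enumerate}
\end{Thm}

The answer to the question is therefore negative in every dimension $d\ge2$, even for entire potentials. By~\cite{GaPS} the restriction on the dimension is necessary.

Theorem~\ref{main} follows from a quantitative statement about periodic potentials. Its essential feature is that the exponent $a$ does not depend on the background $V$.

\begin{Thm}\label{trap}
Let $d\ge2$. There is an integer $a\ge2d+3$, depending only on $d$, with the following property. For each real $2\pi\Z^d$-periodic trigonometric polynomial $V$ there are $K_0$ and $k_0$ such that, for every integer $k\ge k_0$ and for $\e=k^{-a}$, one can find:
\begin{enumerate}
\item a real trigonometric polynomial $W$ with frequencies in $\e^3\Z^d\cap\{|\eta|\le K_0\}$ and with $\sum_\eta|\widehat W(\eta)|\le1/k$;
\item a number $\lambda\in[k^2-1,k^2+2]$ and a nonzero smooth function $u$, supported in $\{|x|\le\e^{-3}\}$, such that
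$$
\|(H_{V+W}-\lambda)u\|_{L^2}\le\e^{3d+1}\|u\|_{L^2}.
$$
\end{enumerate}
\end{Thm}

The proof has three steps.

\subsubsection{The diagonalization}
Section~\ref{scalar} deals with an abstract two-scale system whose leading part has a large kernel. We apply {\bf diagonalization to all orders} twice. The first reduction leaves a finite matrix, and the second leaves a scalar operator. Under suitable conditions this operator is a harmonic oscillator, and it has a localized formal eigenfunction.

\subsubsection{Separation of the Bloch waves}
In Section~\ref{bloch} we select $O(k)$ Bloch waves of $H_V$ with the same energy, close to $k^2$. Consecutive momenta are at bounded distance from each other, and the group velocities surround the origin. A {\bf positive commutator estimate} and a random choice separate these waves from all the others to which they will be coupled.

\subsubsection{Trapping}
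In Section~\ref{trapping} we couple consecutive waves by weak gratings. This produces a mode of zero group velocity, although no single grating changes the momentum by more than a constant. A {\bf slowly varying well} binds that mode. This proves Theorem~\ref{trap}, and Theorem~\ref{main} then follows from Baire's theorem.

\medskip
\noindent{\it Conventions.} We write $D=-i\nabla$. The torus $\T^d=\R^d/2\pi\Z^d$ carries its normalized measure, and scalar products are linear in the first variable. All estimates are meant for $k$ large, with a threshold that may depend on $V$ and $a$. Constants in $O(\cdot)$ may depend on $V$. In a power $k^C$, the exponent may change from line to line. It may depend on $d$, on a Sobolev index or on an order of expansion, but \emph{never on $V$, $k$ or $a$}.

\section{Reduction to a scalar operator}\label{scalar}

Let $\cN$ be a finite set, which may depend on $k$. Put $\cH^s=\ell^2(\cN;H^s(\T^d))$ and $\cH^\infty=\bigcap_s\cH^s$. A vector $F\in\cH^\infty$ is \emph{moderate} if $\|F\|_{\cH^s}\le k^{C_s}$ for every $s$. An operator $B$ on $\cH^\infty$ is \emph{moderate} if for every $s$ there is $s'$ such that $\|BF\|_{\cH^s}\le k^{C_s}\|F\|_{\cH^{s'}}$.

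We introduce a slow variable $X\in\R^d$. An operator on $\cH^\infty\otimes\mathcal S(\R^d_X)$ is \emph{admissible} if it is a sum of terms $BX^\beta D_X^\gamma$, with $B$ moderate and with $|\beta|+|\gamma|$ bounded independently of $k$. Admissible operators form an algebra. In this section $\e$ is a formal parameter.

\begin{Thm}\label{dia}
Let $L(\e)=\sum_{i\ge0}\e^iL_i$ be a formal series of admissible operators. Assume the following.
\begin{itemize}
\item[(H1)] $L_0$ is a symmetric moderate operator on $\cH^\infty$. There are an orthogonal projection $\Pi$ of finite rank, with $\|\Pi\|_{\cH^0\to\cH^s}\le k^{C_s}$, and a symmetric moderate operator $R$, such that
$$
L_0\Pi=R\Pi=0,\qquad L_0R=1-\Pi .
$$
\item[(H2)] One has
$$
L_1=B_1,\qquad L_2=B_2+P\cdot D_X,\qquad L_3=|X|^2+B_3+P'\cdot D_X,
$$
where the $B_i$ and the components of $P,P'$ are symmetric moderate operators on $\cH^\infty$.
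\item[(H3)] The operator $\Gamma=\Pi B_1\Pi$ annihilates a unit vector $\alpha\in\Ran\Pi$, and $-\Gamma\ge k^{-C}$ on the orthogonal complement of $\alpha$ in $\Ran\Pi$.
\item[(H4)] For every $y\in\R^d$, the vector $\Pi(y\cdot P)\alpha$ is orthogonal to $\alpha$ and has norm at least $|y|$.
\end{itemize}
Then there is a Gaussian
\begin{equation}\label{gauss}
g(X)=\exp\bigl(iy_0\cdot X-\tfrac12ZX\cdot X\bigr),\qquad y_0\in\R^d,\quad|y_0|\le k^C,\quad k^{-C}\le Z\le k^C,
\end{equation}
with $Z$ real symmetric, and there are formal series $\nu(\e)=\sum_{i\ge2}\e^i\nu_i$ and $F(\e)=\sum_{i\ge0}\e^iF_i$ such that
\begin{equation}\label{formal}
\bigl(L(\e)-\nu(\e)\bigr)F(\e)=0,\qquad F_0=g\,\alpha .
\end{equation}
Moreover $|\nu_i|\le k^{C_i}$, and $F_i/g$ is a polynomial in $X$ with moderate coefficients, whose degree is bounded independently of $k$.
\end{Thm}

We give the algebraic construction in Section~\ref{construction} and the estimates in Section~\ref{bounds}.

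\subsection{The formal construction}\label{construction}
The following lemma solves all the homological equations of one diagonalization at once.

\begin{Lem}\label{elim}
Let $A=A_0+A_+$ be a formal series of linear operators, with $A_+=O(\e)$. Let $\pi$ and $r$ be operators such that $\pi^2=\pi$, $A_0\pi=0$ and $A_0r=1-\pi$. Put $U=\sum_{l\ge0}(-rA_+)^l\pi$. Then
$$
AU=A^\flat:=\pi A_+\pi-\pi A_+rA_+\pi+\pi A_+rA_+rA_+\pi-\cdots
$$
\end{Lem}

\begin{proof}
Since $U=\pi-rA_+U$, we have $A_0U=-(1-\pi)A_+U$. Hence $AU=\pi A_+U$.
\end{proof}

Leave the $\nu_i$ undetermined, and apply the lemma to $A=L-\nu$, with $\pi=\Pi$ and $r=R$. We get $(L-\nu)U=\e S$, where $S=S_1+\e S_2+\e^2S_3+\cdots$ acts on functions with values in $\Ran\Pi$. Since $R\Pi=\Pi R=0$,
$$
\begin{aligned}
S_1&=\Gamma,\\
S_2&=\Pi(L_2-B_1RB_1)\Pi-\nu_2,\\
S_3&=\Pi(L_3-B_1RL_2-L_2RB_1+B_1RB_1RB_1)\Pi-\nu_3 .
\end{aligned}
$$

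Apply the lemma again, to $A=S$. This time $\pi$ is the orthogonal projection on $\alpha$, and $r$ is the inverse of $\Gamma$ on the orthogonal complement of $\alpha$ in $\Ran\Pi$, with $r\alpha=0$. We get
$$
SU'=\e s_2+\e^2s_3+\cdots,\qquad s_2=\pi S_2\pi,\qquad s_3=\pi S_3\pi-\pi S_2rS_2\pi .
$$
We identify $f(X)\alpha$ with $f(X)$, so that the $s_i$ are scalar differential operators with polynomial coefficients. By construction, $s_i+\nu_i$ depends only on $\nu_2,\dots,\nu_{i-1}$.

By (H4) the coefficient of $D_X$ in $s_2$ vanishes. The real number $\nu_2=\langle(B_2-B_1RB_1)\alpha,\alpha\rangle$ therefore gives $s_2=0$. By (H2),
$$
s_3=q(D_X)+|X|^2-\nu_3,
$$
where $q$ is a real polynomial of degree two. Its quadratic part is
\begin{equation}\label{mass}
q_2(y)=-\bigl\langle r\,\Pi(y\cdot P)\alpha,\Pi(y\cdot P)\alpha\bigr\rangle\ge\|\Gamma\|^{-1}|y|^2,
\end{equation}
by (H3) and (H4).

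Complete the square and rotate the coordinates, so that $q(y)=\sum_lq_l^2(y_l-y_{0,l})^2+\mathrm{const}$, where the numbers $q_l$ are positive. (From now on $q_l$ denotes these numbers only.) Then $q(D_X)+|X|^2$ is a harmonic oscillator. Its ground state is the function (\ref{gauss}) with $Z=\operatorname{diag}(1/q_l)$, and we take for $\nu_3$ its ground energy.

Let $\mathcal P$ be the space of products of $g$ with polynomials. It is preserved by every $s_i$. In the Hermite basis of $\mathcal P$, the operator $s_3$ is diagonal, with eigenvalues $2\sum_l\beta_lq_l$ indexed by multi-indices $\beta$. Put $f_0=g$, and for $i\ge1$ solve successively
$$
s_3f_i=-\sum_{l=1}^is_{3+l}f_{i-l},\qquad f_i\in\mathcal P,\quad f_i\perp g .
$$
The right-hand side contains $\nu_{3+i}$ only through the term $\nu_{3+i}\,g$. One value of $\nu_{3+i}$ makes it orthogonal to $g$, and for this value the equation has a unique solution. The series $F=UU'\bigl(\sum_i\e^if_i\bigr)\alpha$ then satisfies (\ref{formal}).

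\subsection{Polynomial bounds}\label{bounds}
By (H1) and (H3), the vector $\alpha$ and the operators $\Pi,R,\pi,r$ are moderate, and $\|\Gamma\|\le k^C$. Hence $\nu_2$ and the coefficients of $q(y)+\nu_3-\nu_3=q(y)$ are at most $k^C$. Together with (\ref{mass}), this gives $k^{-C}\le q_l\le k^C$, $|y_0|\le k^C$ and $|\nu_3|\le k^C$.

Consider the elements of $\mathcal P$ of degree at most a fixed integer, written in the basis $X^\beta g$. The following maps have matrices bounded by $k^C$:
\begin{itemize}
\item the operators $X_l$ and $D_{X_l}$;
\item the change to the Hermite basis, and its inverse;
\item the inverse of $s_3$ on the orthogonal complement of $g$.
\end{itemize}
Each $\nu_i$ and each $F_i$ is obtained from these maps and from admissible operators in a number of steps that depends only on $i$. The bounds follow by induction, and Theorem~\ref{dia} is proved.\qed

\section{Study of the Bloch waves}\label{bloch}

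Fix $V$ as in Theorem~\ref{trap}. Put $b=1+\|V\|_\infty$, and let $\varrho\ge1$ bound the frequencies of $V$. On $L^2(\T^d)$ we consider
$$
h(\xi)=(D+\xi)^2+V,\qquad G(\xi)=h(\xi)-|\xi|^2=D^2+2\xi\cdot D+V .
$$
The spectrum of $h(\xi)$ is $\Z^d$-periodic in $\xi$, and it has $O(k^d)$ eigenvalues below $2k^2$, uniformly in $\xi$. For $|\xi|=O(k)$ and $|E|=O(k^2)$, elliptic regularity and interpolation give
\begin{equation}\label{elliptic}
\|f\|_{H^{s+2}}=O\bigl(\|(h(\xi)-E)f\|_{H^s}+k^{s+2}\|f\|_{L^2}\bigr),\qquad s\ge0 .
\end{equation}

\subsection{Non-resonant momenta}
Put $\ell=(\log k)^2$, and let $\Pi_\ell$ be the projection on the Fourier modes $|\eta|\le\ell$. We say that $\xi$ is \emph{$\Lambda$-non-resonant} if
$$
\bigl||\eta|^2+2\xi\cdot\eta\bigr|\ge\Lambda\qquad\text{for all }\eta\in\Z^d\text{ with }0<|\eta|\le\ell .
$$

\begin{Lem}\label{nonres}
There is $\Lambda\ge4b$, depending only on $V$, such that the following holds for every $\Lambda$-non-resonant $\xi$. The matrix $\Pi_\ell G(\xi)\Pi_\ell$ on $\Ran\Pi_\ell$ has exactly one eigenvalue $\mu(\xi)$ in $[-b,b]$, and it is simple. Its normalized eigenvector $\psi$, chosen with positive mean, satisfies
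$$
\|D\psi\|\le10^{-3},\qquad\|\psi-1\|\le2\cdot10^{-3},\qquad\|(G(\xi)-\mu(\xi))\psi\|_{H^s}=O(k^{-\infty})
$$
for every $s$. Moreover $\nabla\mu=2\langle D\psi,\psi\rangle$.
\end{Lem}

\begin{proof}
Without $V$, the matrix has the simple eigenvalue $0$, and its other eigenvalues have modulus at least $\Lambda$. This proves the first assertion. The formula for $\nabla\mu$ is first order perturbation theory.

Let $\tau_j$ be the norm of the part of $\psi$ with frequencies $|\eta|>j\varrho$, and put $\kappa=b/(\Lambda-b)$. The eigenvalue equation gives $\tau_0\le\kappa$ and $\tau_j\le\kappa\tau_{j-1}$. Thus
$$
\|D\psi\|^2\le\varrho^2\sum_{j\ge0}(j+1)^2\kappa^{2j+2}\le10^{-6}
$$
if $\Lambda$ is large, and $\|\psi-1\|\le2\tau_0\le2\|D\psi\|$. Finally $(G-\mu)\psi=(1-\Pi_\ell)V\psi$. This function has frequencies at most $\ell+\varrho$, and it involves only the modes of $\psi$ with $|\eta|>\ell-\varrho$. Those have norm $O(\kappa^{\ell/\varrho})=O(k^{-\infty})$.
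\end{proof}

The number $\Lambda$ is fixed from now on.

\subsection{A chain of directions}
A path that goes around the energy sphere must cross resonant zones. The next lemma shows that it can jump over them with steps of bounded length.

\begin{Lem}\label{chain}
For $k$ large there are unit vectors $\omega_1,\dots,\omega_M$, with $M\le k$, such that:
\begin{enumerate}
\item each $k\omega_j$ is $2\Lambda$-non-resonant;
\item $|\omega_{j+1}-\omega_j|=O(1/k)$ for $j<M$;
\item $|\omega_i\pm\omega_j|\ge1/k$ for $i\ne j$;
\item $\max_j\omega_j\cdot y\ge|y|/(3\sqrt d)$ for all $y\in\R^d$.
\end{enumerate}
\end{Lem}

\begin{proof}
In this proof, $c,c',\dots$ denote positive constants that depend only on $d$. Put $\beta_i=2^{(i-1)/d}$ for $1\le i\le d$. For $\eta\in\Z^d\setminus\{0\}$, the number $\eta\cdot\beta$ is a nonzero algebraic integer of $\Q(2^{1/d})$. The product of its conjugates has modulus at least one, so
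\begin{equation}\label{dioph}
|\eta\cdot\beta|\ge c|\eta|^{1-d}.
\end{equation}

Take a simple path along the edges of the box $\prod_i[-\beta_i,\beta_i]$ that visits all its vertices. Cut each edge of the path into segments of length between $K/k$ and $2K/k$, where $K$ is a large constant. We choose one point $x$ in each segment, in the order of the path, and take the vectors $x/|x|$ as the $\omega_j$. Then (2) holds, and $M\le k$ if $K$ is large. Property (4) holds because some vertex $x$ satisfies $x\cdot y/|x|\ge|y|/(2\sqrt d)$. It remains to arrange (1) and (3).

Consider a segment $I$ parallel to the $i$-th axis, parametrized by $s\mapsto x(s)$ with $x_i(s)=s$. Say that $\eta$, with $0<|\eta|\le\ell$, is \emph{active} if
\begin{equation}\label{active}
\bigl||\eta|^2+2k\,\eta\cdot x(s)/|x(s)|\bigr|<2\Lambda
\end{equation}
for some $s\in I$. In that case $\eta\cdot x(s)=O(\ell^2/k)$ on the whole of $I$, so $\eta_i\ne0$ by (\ref{dioph}).

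Suppose that $\eta$ and $\eta'$ are both active. The integer vector $\eta_i'\eta-\eta_i\eta'$ has length at most $2\ell^2$, and its $i$-th coordinate is zero. Its scalar product with $x(s)$ is $O(\ell^3/k)$, so it vanishes by (\ref{dioph}). All the active vectors are therefore integer multiples $p\eta^0$ of one primitive vector $\eta^0$.

Put $\tau(s)=2k\,\eta^0\cdot x(s)/|x(s)|$. Since $\eta^0_i\neq0$ and $\eta^0\cdot x(s)=O(\ell^2/k)$, we have $ck\le|\tau'|\le c'k|\eta^0|$ on $I$. For $\eta=p\eta^0$, condition (\ref{active}) reads
$$
\bigl|\tau(s)+p|\eta^0|^2\bigr|<2\Lambda/|p| .
$$
It can hold on $I$ for at most $2c'K+4\Lambda+1$ values of $p$. Each of them excludes a set of measure at most $4\Lambda/(ck|p|)$. Condition (1) thus excludes a subset of $I$ of measure at most $c''\Lambda\log(K+\Lambda)/k$.

The radial projection of the boundary of the box onto the sphere is bi-Lipschitz. Hence only a bounded number of the points already chosen can interfere with (3) on $I$, and together they exclude a set of measure at most $c'''/k$. For $K$ large, the two excluded sets do not cover $I$.
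\end{proof}

\subsection{Separation of the eigenvalues}
Let $e_1,\dots,e_M$ be the canonical basis of $\Z^M$. Put
$$
m=3d+1,\qquad\sigma=k^{-2m-3d-5},\qquad\cN=\Bigl\{n\in\Z^M:\ \sum_jn_j=1,\ \sum_j|n_j|\le2m+3\Bigr\}.
$$
The set $\cN$ has at most $k^{2m+4}$ elements. Given vectors $\xi_1,\dots,\xi_M\in\R^d$, we write $\xi[n]=\sum_jn_j\xi_j$. These are the momenta that the gratings will generate.

\begin{Prop}\label{separation}
For $k$ large there are $E\in[k^2,k^2+1]$ and $\Lambda$-non-resonant vectors $\xi_j=k\omega_j+O(1/k)$ with the following properties.
\begin{enumerate}
\item The operator $h(\xi_j)$ has exactly one eigenvalue $E_j$ in $(E-\sigma,E+\sigma)$. It is simple, and $E_j=E+O(k^{-\infty})$. It has a normalized eigenfunction $\varphi_j$ such that $\varphi_j-\psi_j=O(k^{-\infty})$ in every $H^s$, where $\psi_j$ is given by Lemma~\ref{nonres} at $\xi_j$.
\item If $n\in\cN$ is not one of the $e_j$, then $\dist\bigl(E,\spec h(\xi[n])\bigr)\ge\sigma$.
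\item If $i\ne j$, then $\dist(\xi_i-\xi_j,\Z^d)\ge\sigma$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Step 1: a random choice.}
Consider the points $\xi=y+t\omega_j$ with $y\perp\omega_j$, $|y|\le1/k$ and $|t-k|\le(b+1)/k$. They are $\Lambda$-non-resonant. The function $|\xi|^2+\mu(\xi)$ has $t$-derivative $2k+O(1)$, and for fixed $y$ it takes each value $E\in[k^2,k^2+1]$ exactly once. Call $t_j(E,y)$ the corresponding value of $t$. Since $|\nabla\mu|\le2\cdot10^{-3}$,
\begin{equation}\label{slope}
|\nabla_yt_j|\le\frac1{100k}.
\end{equation}
Choose $E,y_1,\dots,y_M$ independently and uniformly in their ranges, and put $\xi_j=y_j+t_j(E,y_j)\omega_j$. We show that (1)--(3) hold with positive probability.

\smallskip
\emph{Step 2: the positive commutator.}
Fix $j$ and $y$, and let $t$ vary. Let $G^\perp(t)$ be the compression of $G(y+t\omega_j)$ to the functions of mean zero. Its ordered eigenvalues are continuous and piecewise analytic in $t$~\cite[Chapter VII]{Kato}. The derivative $\partial_tG=2\omega_j\cdot D$ represents the commutator $i[H_V,\omega_j\cdot x]$, minus the constant $2t$. For an eigenvalue $\gamma$ with normalized eigenfunction $f$, it gives, at almost every $t$,
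\begin{equation}\label{virial}
t\,\partial_t\gamma=\langle2t\,\omega_j\cdot Df,f\rangle=\gamma-\langle Vf,f\rangle-2\langle y\cdot Df,f\rangle-\|Df\|^2 .
\end{equation}
The same identity holds for $\mu$ and $\psi$, and it shows that $t\,\partial_t\mu=O(1)$.

Suppose that $|\gamma-\mu|\le1$. Since $f$ has mean zero, the eigenvalue equation and non-resonance give
$$
\|\Pi_\ell f\|\le\frac b{\Lambda-b-1}\le\frac12 .
$$
Thus $\|Df\|^2\ge3\ell^2/4$, and (\ref{virial}) yields $t\,\partial_t\gamma\le-\ell^2/2$. We conclude that
$$
\partial_t(\gamma-\mu)\le-1/k\qquad\text{almost everywhere on }\{|\gamma-\mu|\le1\}.
$$
The truncation of $\gamma-\mu$ to $[-\sigma,\sigma]$ is then nonincreasing, and the set $\{t:|\gamma-\mu|<\sigma\}$ has measure at most $2k\sigma$. Only the first $O(k^d)$ eigenvalues can contribute, and $\partial E/\partial t=O(k)$. So, except with probability $O(Mk^{d+2}\sigma)$, for every $j$ the number $\mu(\xi_j)$ is at distance at least $\sigma$ from the spectrum of the corresponding operator $G^\perp$.

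On this event, interlacing shows that $h(\xi_j)$ has at most one eigenvalue in $(E-\sigma,E+\sigma)$, counted with multiplicity. By Lemma~\ref{nonres}, $(h(\xi_j)-E)\psi_j=O(k^{-\infty})$. The spectral theorem and (\ref{elliptic}) now give (1).

\smallskip
\emph{Step 3: distribution of the other momenta.}
Let $n\in\Z^M$ satisfy $\sum_j|n_j|\le2m+3$ and have two nonzero entries $n_i$ and $n_j$. We claim that, for every measurable $\Z^d$-periodic set $B\subset\R^d$,
\begin{equation}\label{density}
\mathbf P\bigl(\xi[n]\in B\mid E\bigr)=O\bigl(k^{2d}\,|B\cap[0,1]^d|\bigr).
\end{equation}

Let $\theta$ be a unit vector orthogonal to $\omega_j$ in the plane of $\omega_i$ and $\omega_j$. By Lemma~\ref{chain}(3), $|\theta\cdot\omega_i|\ge1/(2k)$. It follows that
$$
|Y|+|S|\le5k\,|Y+S\theta|\qquad\text{for }Y\perp\omega_i,\ S\in\R .
$$
Freeze all the variables except $y_i$ and $s=y_j\cdot\theta$. If these change by $\delta y$ and $\delta s$, then $\xi[n]$ changes by $Y+S\theta$, with $Y=n_i\delta y$ and $S=n_j\delta s$, plus an error. By (\ref{slope}) the error is at most $(|Y|+|S|)/(100k)$.

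The map $(y_i,s)\mapsto\xi[n]$ is therefore injective, and its inverse is $10k$-Lipschitz. Its image has diameter $O(1/k)$. The preimage of $B$ thus has measure $O(k^d|B\cap[0,1]^d|)$. Integrating in the other $d-2$ components of $y_j$, and dividing by the volumes of the two balls, we obtain (\ref{density}).

\smallskip
\emph{Step 4: conclusion.}
Put $B_E=\{\zeta:\dist(E,\spec h(\zeta))<\sigma\}$. By Fubini's theorem,
$$
\int_{k^2}^{k^2+1}|B_E\cap[0,1]^d|\,dE=O(k^d\sigma).
$$
An element of $\cN$ other than the $e_j$ has at least two nonzero entries. By (\ref{density}), property (2) fails with probability $O(k^{2m+4}k^{3d}\sigma)=O(1/k)$. Applying (\ref{density}) to $n=e_i-e_j$, we see that (3) fails with probability $O(k^{2d+2}\sigma^d)$. All three failure probabilities tend to zero.
\end{proof}

\section{Trapping of the Bloch waves}\label{trapping}

We keep the objects given by Proposition~\ref{separation}. We put $\e=k^{-a}$, where the integer $a$ will be fixed at the end of Section~\ref{wave}.

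\subsection{The perturbation}
The group velocity of the $j$-th wave is
$$
v_j=2\langle(D+\xi_j)\varphi_j,\varphi_j\rangle=2k\omega_j+O(1).
$$
By Lemma~\ref{chain}(4), the convex hull of the $v_j$ contains the ball of radius $k/(2\sqrt d)$ about the origin. Put $c=1/(6\sqrt d)$. The hull then contains $-cM^{-1}\sum_jv_j$, which we write as a convex combination $\sum_j\theta_jv_j$. Define $\alpha_j>0$ by $\alpha_j^2=(\theta_j+c/M)/(1+c)$. Then
\begin{equation}\label{weights}
\sum_j\alpha_j^2=1,\qquad\alpha_j^2\ge\frac c{2M},\qquad\sum_j\alpha_j^2v_j=0,\qquad\sum_j\alpha_j^2(v_j\cdot y)^2\ge|y|^2 .
\end{equation}
The last inequality holds for $k$ large, because $M\le k$ and $\max_j v_j\cdot y\ge k|y|/(2\sqrt d)$.

Let $\Gamma$ be the $M\times M$ tridiagonal matrix with entries
$$
\Gamma_{j,j+1}=\Gamma_{j+1,j}=1,\qquad\Gamma_{jj}=-\frac{\alpha_{j-1}+\alpha_{j+1}}{\alpha_j},
$$
where $\alpha_0=\alpha_{M+1}=0$. It annihilates $(\alpha_j)$. For a vector $z=(\alpha_jf_j)$ one has
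$$
-\langle\Gamma z,z\rangle=\sum_{j<M}\alpha_j\alpha_{j+1}|f_{j+1}-f_j|^2 .
$$
If $z$ is orthogonal to $(\alpha_j)$, then $\sum_j\alpha_j^2f_j=0$, so that $\|z\|^2\le\max_j|f_j|^2\le M\sum_j|f_{j+1}-f_j|^2$. Therefore
\begin{equation}\label{gap}
-\Gamma\ge\frac c{2M^2}\qquad\text{on the orthogonal complement of }(\alpha_j).
\end{equation}

We realize the diagonal of $\Gamma$ by detuning the waves, and its other entries by gratings. Put
$$
\zeta_j=\Gamma_{jj}\frac{v_j}{|v_j|^2},\qquad w_j=\frac1{\langle\varphi_j,\varphi_{j+1}\rangle}.
$$
Since $\Gamma_{jj}=O(\sqrt k)$, we have $|\zeta_j|\le1$. By Lemma~\ref{nonres}, $|w_j|\le2$. Choose $\zeta_j'\in\R^d$ with $|\zeta_j'|\le\sqrt d$ such that
$$
\tilde\xi_j:=\xi_j+\e\zeta_j+\e^3\zeta_j'\in\e^3\Z^d .
$$
The perturbation is
\begin{equation}\label{defW}
W(x)=2\e\operatorname{Re}\sum_{j<M}w_je^{i(\tilde\xi_{j+1}-\tilde\xi_j)\cdot x}+2\e\sum_{l=1}^d\bigl(1-\cos(\e^3x_l)\bigr).
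\end{equation}
Its frequencies lie in $\e^3\Z^d$, and by Lemma~\ref{chain}(2) they are bounded independently of $k$. Moreover $\sum_\eta|\widehat W(\eta)|\le4\e(M+d)\le1/k$ as soon as $a\ge3$. This is Point (1) of Theorem~\ref{trap}.

\subsection{The two-scale operator}
We use the spaces $\cH^s$ of Section~\ref{scalar}, built on the set $\cN$. To a function $F=(F_n(x,X))_{n\in\cN}$ we associate
$$
JF(x)=\sum_{n\in\cN}e^{i\tilde\xi[n]\cdot x}F_n(x,\e^2x).
$$
With the convention that $F_n=0$ for $n\notin\cN$, put
$$
(TF)_n=\sum_{j<M}\bigl(w_jF_{n-e_{j+1}+e_j}+\overline{w_j}\,F_{n+e_{j+1}-e_j}\bigr).
$$
Let $E_n=E_j$ if $n=e_j$, and $E_n=E$ otherwise. Define
\begin{equation}\label{defL}
\begin{aligned}
L(\e)={}&\bigoplus_{n\in\cN}\Bigl[\bigl(D_x+\xi[n]+\e\zeta[n]+\e^2D_X+\e^3\zeta'[n]\bigr)^2+V(x)-E_n\Bigr]\\
&+\e T+2\e\sum_{l=1}^d\bigl(1-\cos(\e X_l)\bigr).
\end{aligned}
\end{equation}

The \emph{level} of $n$ is the integer $\frac12(\sum_j|n_j|-1)$. The $e_j$ are the points of level $0$, and $\cN$ consists of the levels $0,\dots,m+1$. The operator $T$ changes the level by at most one. If $F$ vanishes on level $m+1$, no shift in $T$ takes its support out of $\cN$, and the chain rule gives
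\begin{equation}\label{intertwine}
(H_{V+W}-E)JF=J\Bigl(L(\e)+\bigoplus_n(E_n-E)\Bigr)F .
\end{equation}

We now expand (\ref{defL}) in powers of $\e$, keeping the vectors $\zeta_j'$ fixed. Write $p_n=D_x+\xi[n]$. The first coefficients are
$$
\begin{aligned}
L_0&=\bigoplus_n\bigl(h(\xi[n])-E_n\bigr),&
L_1&=T+\bigoplus_n2\zeta[n]\cdot p_n,\\
L_2&=\bigoplus_n\bigl(|\zeta[n]|^2+2p_n\cdot D_X\bigr),&\quad
L_3&=|X|^2+\bigoplus_n\bigl(2\zeta'[n]\cdot p_n+2\zeta[n]\cdot D_X\bigr).
\end{aligned}
$$
All the $L_i$ are admissible. The exponents in their bounds do not depend on $a$, because $a$ enters only through the bounded vectors $\zeta_j'$. Let us check the assumptions of Theorem~\ref{dia}.

\begin{itemize}
\item Let $\Phi_j\in\cH^\infty$ be equal to $\varphi_j$ at the site $e_j$ and to zero elsewhere. By Proposition~\ref{separation}, the $\Phi_j$ form an orthonormal basis of $\ker L_0$, and the rest of the spectrum of $L_0$ lies at distance at least $\sigma/2$ from zero. Let $\Pi$ be the projection on the kernel and $R$ the reduced inverse. Then (H1) follows from (\ref{elliptic}).
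\item Assumption (H2) holds with $P=\bigoplus_n2p_n$.
\item The only points of level $0$ reached from $e_j$ by $T$ are $e_{j\pm1}$. We have $\langle L_1\Phi_j,\Phi_{j+1}\rangle=w_j\langle\varphi_j,\varphi_{j+1}\rangle=1$ and $\langle L_1\Phi_j,\Phi_j\rangle=\zeta_j\cdot v_j=\Gamma_{jj}$. So $\Pi L_1\Pi$ has matrix $\Gamma$, and (H3) follows from (\ref{gap}), with $\alpha=\sum_j\alpha_j\Phi_j$.
\item Finally $\Pi(y\cdot P)\alpha=\sum_j\alpha_j(y\cdot v_j)\Phi_j$, so (H4) follows from (\ref{weights}).
\end{itemize}

Theorem~\ref{dia} provides $g$, the $\nu_i$ and the $F_i$. We claim that $F_i$ vanishes on all levels greater than $i$. This is true for $F_0$. At a site $n$ of level greater than $i\ge1$, the coefficient of $\e^i$ in (\ref{formal}) expresses $(h(\xi[n])-E)F_{i,n}$ in terms of $F_0,\dots,F_{i-1}$. Only $T$ changes the site, so this expression vanishes by induction. Since $h(\xi[n])-E$ is invertible, the claim follows.

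\subsection{The trapped wave}\label{wave}
Give $\e$ its value $k^{-a}$ again, and put
$$
F=\sum_{i=0}^m\e^iF_i,\qquad\nu=\sum_{i=2}^m\e^i\nu_i,\qquad u_0=JF .
$$
The function $F$ vanishes on level $m+1$, so (\ref{intertwine}) applies.

Suppose that $\tilde F/g$ is a polynomial of bounded degree with moderate coefficients. By Sobolev's embedding and the bound on the size of $\cN$,
\begin{equation}\label{pointwise}
|J\tilde F(x)|+|\nabla J\tilde F(x)|\le k^C(1+|X|)^C|g(X)|,\qquad X=\e^2x .
\end{equation}
The right-hand side has norm at most $k^C\e^{-d}$ in $L^2(\R^d_x)$.

In $(L(\e)-\nu)F$, the terms of order $\e^i$ with $i\le m$ cancel by (\ref{formal}). The Taylor remainder of the last sum in (\ref{defL}) is $O(\e^{m+1}(1+|X|)^{m+1})$, and $E_n-E=O(k^{-\infty})$. Hence
\begin{equation}\label{residual}
\|(H_{V+W}-E-\nu)u_0\|_{L^2}\le k^C\e^{m+1}\e^{-d}.
\end{equation}

We also need a lower bound on $u_0$. By (\ref{pointwise}) and Proposition~\ref{separation}(1), $u_0$ differs by at most $k^C\e\,\e^{-d}$ in $L^2$ from
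$$
u_*(x)=g(\e^2x)\sum_j\alpha_je^{i\tilde\xi_j\cdot x}\psi_j(x).
$$
The sum is a trigonometric polynomial with at most $k^C$ frequencies $\tilde\xi_j+\eta$. The squared moduli of its coefficients add up to one. If $a$ is large, Proposition~\ref{separation}(3) shows that these frequencies are at mutual distance at least $\sigma/2$.

The Fourier transform of $|g(\e^2x)|^2$ is a Gaussian of width at most $\e^2k^C$. For $a$ large it is therefore $O(k^{-\infty})$ at distance $\sigma/2$ or more from the origin. The cross terms in $\|u_*\|^2$ are thus negligible, and
$$
\|u_*\|_{L^2}^2=\e^{-2d}\|g\|_{L^2}^2+O(k^{-\infty}).
$$
Since $\|g\|_{L^2}\ge k^{-C}$, we obtain, for $a$ large,
\begin{equation}\label{lower}
\|u_0\|_{L^2}\ge k^{-C}\e^{-d}.
\end{equation}

Let $\chi$ be smooth, supported in the unit ball and equal to one on the ball of radius $1/2$. Put $u(x)=\chi(\e^3x)u_0(x)$. Wherever the cutoff differs from one, we have $|X|\ge1/(2\e)$. On the other hand $|g(X)|\le\exp(-k^{-C}|X|^2)$. For $a$ large, (\ref{pointwise}) shows that the cutoff affects (\ref{residual}) and (\ref{lower}) only by $O(k^{-\infty})$.

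Put $\lambda=E+\operatorname{Re}\nu$. Since $H_{V+W}$ is self-adjoint, dropping the imaginary part of $\nu$ does not increase the residual. As $m=3d+1$, we arrive at
$$
\|(H_{V+W}-\lambda)u\|_{L^2}\le k^C\e^{3d+2}\|u\|_{L^2},\qquad|\lambda-E|\le k^C\e^2 .
$$
Every lower bound imposed on $a$, and every exponent $C$ above, depends only on $d$. We fix an integer $a\ge2d+3$ that exceeds all of them. Theorem~\ref{trap} is proved.\qed

\subsection{The generic potential}
We now prove Theorem~\ref{main}, with
$$
A=\tfrac32da+1 .
$$
Let $\cL$ be $\cL^\omega$ or $\cL^\infty$. For each integer $i\ge1$, let $\mathcal U_i$ be the set of $V\in\cL$ for which there exist $\lambda\ge i$ and $0<\delta<\lambda^{-A-d}$ such that
$$
N_V(\lambda+\delta)-N_V(\lambda-\delta)\ge\lambda^{-A}.
$$
This set is open, by Point (1) of the Proposition in the Appendix.

To show that it is dense, take $V\in\mathcal T$, with frequencies in $p^{-1}\Z^d$ for some integer $p$. The function $\tilde V(x)=p^2V(px)$ is $2\pi\Z^d$-periodic. Theorem~\ref{trap}, applied to $\tilde V$, gives a perturbation $\tilde W_k$ and an energy $\tilde\lambda_k$. Put
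$$
W_k(x)=p^{-2}\tilde W_k(x/p),\qquad\lambda_k=p^{-2}\tilde\lambda_k,\qquad\delta_k=2p^{-2}k^{-(3d+1)a}.
$$
The frequencies of $W_k$ stay bounded and the sum of the moduli of its coefficients tends to zero. Hence $W_k\to0$ in $\cL$.

The potential $\tilde V+\tilde W_k$ is $2\pi k^{3a}\Z^d$-periodic, and the function $u$ of Theorem~\ref{trap} is supported inside one period cell. Point (2) of the Proposition in the Appendix, and a dilation, give
$$
N_{V+W_k}(\lambda_k+\delta_k)-N_{V+W_k}(\lambda_k-\delta_k)\ge(2\pi p)^{-d}k^{-3da}.
$$
Now $\lambda_k^{-A}$ is of order $k^{-3da-2}$, and $\lambda_k^{-A-d}$ is of order $k^{-3da-2d-2}$. Since $a\ge2d+3$, we have $V+W_k\in\mathcal U_i$ for $k$ large. Thus $\mathcal U_i$ is dense.

By Baire's theorem, $\bigcap_i\mathcal U_i$ is a dense $G_\delta$ set, and its elements satisfy Point (1) of Theorem~\ref{main}.

Let $\Theta$ be as in Point (2). Its increment between $\lambda_i-\lambda_i^{-A-d}$ and $\lambda_i+\lambda_i^{-A-d}$ is $O(\lambda_i^{-A-d/2})$. If $N_V-\Theta$ were $o(\lambda^{-A})$, the increment of $N_V$ would be $o(\lambda_i^{-A})$, which contradicts Point (1). Finally, suppose that $N_V$ had a complete expansion in powers and logarithms. Since $N_V(\lambda)=O(\lambda^{d/2})$, a long enough partial sum would be such a function $\Theta$. Theorem~\ref{main} is proved.\qed

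\subsection{Perspectives}
We have made no attempt to optimize $A$, and we do not determine the first term of (\ref{expansion}) that can fail. Our perturbations introduce new frequencies at each stage, so the argument says nothing about quasi-periodic potentials. It also traps only a small part of the waves at a given energy. Opening spectral gaps of polynomial length in this way would require control of the whole energy surface, including its resonant zones.

\section*{Appendix: a counting result}

We record the two properties of the integrated density of states that were used above.

\medskip
\noindent{\bf Proposition.} {\it
\begin{enumerate}
\item If $V$ and $V'$ are uniformly almost periodic and $\|V-V'\|_\infty\le r$, then $N_V(\lambda)\le N_{V'}(\lambda+r)$ for all $\lambda$.
\item Let $V$ be continuous and periodic, with an open cube $\Omega$ as period cell. Suppose that $u\in C_c^\infty(\Omega)$ is nonzero and that $\|(H_V-\lambda)u\|\le\delta\|u\|$, with $\delta>0$. Then
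$$
N_V(\lambda+2\delta)-N_V(\lambda-2\delta)\ge|\Omega|^{-1}.
$$
\end{enumerate}}

\begin{proof}
Point (1) is the min-max principle on large cubes, followed by passage to the limit.

For Point (2), recall from Floquet theory~\cite[Section XIII.16]{RS} that $|\Omega|N_V$ is the average, over the quasimomentum, of the counting function of $H_V$ on $\Omega$ with quasi-periodic boundary conditions. The function $u$ belongs to the domain of each of these operators. Each of them therefore has an eigenvalue in $[\lambda-\delta,\lambda+\delta]$.
\end{proof}

\end{document}
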